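# Prandtl–Batchelor flows in arbitrary smooth simply connected domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study steady Navier–Stokes flow driven by a sliding wall in a smooth, bounded, simply connected planar domain. Whenever the periodic Prandtl problem has a solution with positive velocity, we prove that this solution is unique and describes a family of exact Navier–Stokes flows. These flows converge to the constant-vorticity Euler flow selected by the Feynman–Lagerstrom criterion. We also construct the layer under an explicit large-data condition. This proves a conjecture of Drivas, Iyer and Nguyen, without its single-eddy hypothesis. It also justifies the Batchelor–Wood formula in the disk for every smooth positive wall speed.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be bounded, simply connected and smooth. Let $s\in\mathbb T=\mathbb R/\ell\mathbb Z$ be counterclockwise arclength on $\partial\Omega$, and let $\tau$ be the unit tangent. Given a smooth $f>0$, consider

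$$\mathbf u\cdot\nabla\mathbf u+\nabla p=\nu\Delta\mathbf u,\qquad \operatorname{div}\mathbf u=0,\qquad \mathbf u|_{\partial\Omega}=f\tau .\tag{1}$$

Write $\varepsilon=\sqrt\nu$, $d=\operatorname{dist}(\cdot,\partial\Omega)$ and $\nabla^\perp=(\partial_2,-\partial_1)$. Near the wall we use coordinates $(s,y)$ with $y=d$. Define

$$-\Delta\psi_*=1,\qquad \psi_*|_{\partial\Omega}=0,\qquad \mathbf u_*=\nabla^\perp\psi_*,\qquad q(s)=\partial_y\psi_*(s,0).$$

Thus $\mathbf u_*$ is the Euler flow of vorticity one. Its slip speed $q$ is positive by Hopf's lemma.

Prandtl and Batchelor [2] predicted that inviscid limits with closed streamlines have the form $\omega\mathbf u_*$. Feynman and Lagerstrom [8] proposed that $\omega$ is selected by the existence of a periodic boundary layer. In von Mises variables this means the following.

**Definition.** A *positive layer* for $f$ is a number $\omega>0$ and a smooth function $u>0$ on $\Sigma=\mathbb T\times[0,\infty)$ such that $Q=u^2-\omega^2q^2$ satisfies

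$$Q_s=uQ_{\eta\eta},\qquad u(s,0)=f(s),\qquad Q\to0\ \text{ uniformly as }\eta\to\infty.\tag{2}$$

Its stream function $\Psi(s,z)$ is defined by $z=\int_0^{\Psi}d\eta/u(s,\eta)$.

### Previous results

- Kim [12] constructed the layer in a disk for nearly constant $f$. Fei, Gao, Lin and Tao [6, 7] constructed the corresponding Navier–Stokes solutions in a disk and in an annulus.
- Later constructions treat a disk with a point vortex [4], a channel with Navier friction [3], and a channel with counter-moving walls [11]. All use rotational or translational symmetry. When the layer is present at leading order, they require nearly constant wall data.
- Gui, Xie and Xu [9] proved that smooth, locally strong inviscid limits in bounded domains have constant vorticity. They do not construct such limits for prescribed wall data.
- Drivas, Iyer and Nguyen [5, Theorem 3] solved (2) in general domains for $f=q+\delta g$ with $\delta$ small. They obtained
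$$\omega^2=\frac{\int qf^2\,ds}{\int q^3\,ds}+O(\delta^2).\tag{3}$$

**Conjecture** [5, Conjecture 1]. *Suppose $\psi_*$ has a single, nondegenerate critical point. For $f=q+\delta g$ with $\delta$ small, a sequence of solutions of (1) converges weakly in $L^2$ to $\omega\mathbf u_*$, where $\omega$ is the constant in (3).*

Work on ellipses is announced in [5]. I know of no proof for any noncircular domain.

### New results

**Theorem 1.** Let $\Omega$ be any smooth bounded simply connected domain, and let $f$ admit a positive layer $(\omega,u)$. For all small $\nu$, problem (1) has a smooth solution $\mathbf u^\nu$ with

$$\big\|\mathbf u^\nu-\omega\mathbf u_*-\chi(y)\big(\Psi_z(s,y/\sqrt\nu)-\omega q(s)\big)\tau\big\|_{L^\infty(\Omega)}\le C\sqrt\nu,$$

where $\chi$ is a cutoff equal to $1$ near the wall. In particular, $\|\mathbf u^\nu-\omega\mathbf u_*\|_{L^2}\le C\nu^{1/4}$. On each compact subset of $\Omega$, the vorticity equals $\omega+O(\sqrt\nu)$, and its oscillation is $O(\nu^m)$ for every $m$.

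**Theorem 2.**

(a) Each $f$ has at most one positive layer.

(b) The set of smooth $f>0$ having a positive layer is open in the $C^2$ topology.

(c) Put $\Lambda=\max(f/q)^2$ and $q_0=\min q$. A positive layer exists if
$$f^2>\Lambda\,(q^2-q_0^2)\quad\text{on }\partial\Omega.\tag{4}$$

**Corollary 3.** The conclusion of Theorem 1 holds in each of the following cases.

(i) $\Omega$ is arbitrary and $f=q+\delta g$ with $\delta$ small. Here $\omega$ is the constant in (3). So the conjecture is true, with no condition on the critical points of $\psi_*$.

(ii) $\Omega$ is a disk of radius $R$ and $f$ is any smooth positive function. Here $\omega$ is given by the Batchelor–Wood formula [2, 15], $\omega^2=4R^{-2}\ell^{-1}\int f^2ds$.

(iii) $\Omega$ is an ellipse of aspect ratio less than $\sqrt2$, and $f$ is constant.

Theorem 1 assumes no smallness and no stability of the layer. I make no claim about data without a positive layer, or about uniqueness among all solutions of (1).

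### Method

The starting point is the scheme of Chen, Wang and Wang [3], which builds on [6]. The far-field constant is an unknown, solved for together with the layer in von Mises variables. The interior flow has exactly constant vorticity at every order, and its free constants absorb the far-field values of the higher layers.

Two further ingredients remove symmetry and smallness. A nodal-domain argument, in the spirit of Sturm theory [1], combines with Prandtl scaling to show that every positive layer is nondegenerate. A weighted form of Batchelor's flux identity then confines vorticity perturbations, up to a constant, to the layer.

The quotient multiplier in Lemma 8 comes from Guo and Nguyen [10]. Streamline-adapted cutoffs and a compactness argument were used in a channel in [11].

We use standard parabolic theory [13]: maximum principles, Schauder estimates, the Krylov–Safonov Hölder and Harnack estimates, and Moser's local bound for subsolutions. We also use that $\Delta^2:H^{k}\cap H^2_0\to H^{k-4}$ is an isomorphism for $k=3,4$ [14].

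## 2. The periodic layer

Let $\mathcal E$ be the class of smooth functions on $\Sigma$ that decay exponentially together with each derivative. Let $C^\alpha$ and $C^{2+\alpha}$ be the parabolic Hölder spaces on $\Sigma$, with $s$ as time. A subscript $\gamma$ denotes the space multiplied by $e^{-\gamma\eta}$.

**Lemma 4.** Let $a\in C^\alpha$ with $0<a_0\le a\le a_1$, and let $0<\gamma\le\gamma_0(a_0,a_1,\ell)$. For $G\in C^\alpha_\gamma$ and $k\in C^{1+\alpha/2}(\mathbb T)$, the problem

$$P_s-aP_{\eta\eta}=G,\qquad P(\cdot,0)+\mu q^2=k,\qquad P\to0\ \text{ uniformly as }\eta\to\infty$$

has a unique classical solution $(P,\mu)$ with $\mu\in\mathbb R$. Moreover $P\in C^{2+\alpha}_\gamma$, and

$$|\mu|+\sup e^{\gamma\eta}|P|\le C(a_0,a_1,\gamma,q)\big(\sup|k|+\sup e^{\gamma\eta}|G|\big).$$

If $G=0$, then $P$ lies between the minimum and maximum of $k-\mu q^2$.

*Proof.* Normalize the data to have size one. First set $\mu=0$ and seek a bounded solution. Bounded periodic solutions obey the comparison principle, as one sees by adding $\delta\eta$ and letting $\delta\to0$. Existence follows by solving on $\mathbb T\times[0,n]$ and letting $n\to\infty$, with the barrier $1+C(1-e^{-\gamma\eta})$.

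Let $o(t)$ be the oscillation of $P$ on $\{\eta\ge t\}$. Suppose first that $G=0$. By periodicity, Harnack's inequality compares all values of $P-\inf_{\eta\ge t}P$ on the circle $\eta=t+1$. Hence $o(t+1)\le\theta\, o(t)$, where $\theta=\theta(a_0,a_1,\ell)<1$.

For general $G$, the barrier shows that on $\{\eta\ge t\}$ the function $P$ differs by at most $Ce^{-\gamma t}$ from the homogeneous solution with the same trace. Thus
$$o(t+1)\le\theta\, o(t)+Ce^{-\gamma t}.$$
Choose $\gamma_0$ with $e^{-\gamma_0}>\theta$. Then $P$ converges to a constant at rate $e^{-\gamma\eta}$.

The homogeneous solution with trace $q^2$ has limit at least $q_0^2$. So exactly one $\mu$ makes the limit zero. Schauder estimates finish the proof. ∎

For a positive layer, the Krylov–Safonov estimate gives $u\in C^\alpha$ for some $\alpha$. Lemma 4 and Schauder estimates then give $Q\in\mathcal E$ and $u-\omega q\in\mathcal E$.

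**Lemma 5 (nodal lemma).** Let $\inf a>0$, let $a-a_\infty(s)\in\mathcal E$ for a smooth $a_\infty$, and let $b\in\mathcal E$. Suppose $Z\in\mathcal E$ solves
$$MZ:=Z_s-aZ_{\eta\eta}-bZ=0.$$
If $Z(\cdot,0)$ vanishes identically or vanishes nowhere, then $Z\equiv0$.

*Proof.* Suppose $Z\not\equiv0$. Call the components of $\{Z\ne0\}$ nodal domains. At most one meets $\{\eta=0\}$, and it then contains that circle.

Put $h=2-(1+\eta)^{-1}\in[1,2]$. Since $Mh=2a(1+\eta)^{-3}-bh$, there is $R$ such that $Mh>0$ for $\eta\ge R$.

Lift $Z$ to $\mathbb R\times[0,\infty)$. Let $D$ be a union of nodal domains of the lift that do not meet $\{\eta=0\}$. Put $v=|Z|\mathbf 1_D$, extended by zero to $\eta<0$.

*Claim.* There is $\delta>0$, independent of $D$, with the following property. If $v/h$ attains a positive maximum over $\{s\le s_*\}$ at $(s_*,\eta_*)$, then
$$\big|D\cap\big((s_*-\ell,s_*)\times(0,R+1)\big)\big|\ge\delta.\tag{5}$$

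Indeed, let $m$ be that maximum. At $(s_*,\eta_*)$ we have $0\le M(v-mh)=-mMh$, so $\eta_*<R$.

Extend $a$ evenly in $\eta$. The Lipschitz function $v$ satisfies $v_s-av_{\eta\eta}\le\|b\|_\infty v$ weakly. To see this, approximate $v$ by $\beta(v)$, with $\beta$ smooth, convex and zero near $0$. Moser's local bound gives
$$m\le v(s_*,\eta_*)\le C\|v\|_{L^2((s_*-\ell,s_*)\times(0,R+1))}.$$
Since $v\le2m$ on this rectangle, (5) follows.

*Step 1: there are finitely many nodal domains in $\Sigma$.* Take one not meeting the wall, and let $D$ be its full preimage. Then $v$ is periodic and decays, so $v/h$ attains its maximum. By (5), the domain has area at least $\delta$ in $\mathbb T\times(0,R+1)$.

*Step 2: each nodal domain contains a noncontractible closed curve.* Suppose one does not. It then misses the wall, and a connected lift $D$ projects injectively to $\Sigma$. So $D$ has finite area in every strip $\{\eta<R'\}$. Since $v$ is Lipschitz and decays in $\eta$, it follows that $v\to0$ as $|s|+\eta\to\infty$.

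Choose $S$ with $|D\cap\{s\le S,\ \eta<R+1\}|<\delta$. The claim forces $v=0$ for $s\le S$. For $\lambda>\|b\|_\infty$, the function $e^{-\lambda s}v$ therefore attains a positive maximum in $D$. At that point $0=Mv\ge(\lambda-b)v>0$, a contradiction.

*Step 3.* Choose a simple noncontractible closed curve in each nodal domain. These finitely many disjoint curves are nested. Let $\Gamma$ be the one nearest to $\eta=\infty$, and assume $Z>0$ on $\Gamma$.

No other nodal domain crosses $\Gamma$, so $Z\ge0$ beyond $\Gamma$. By the strong maximum principle, a zero at large $\eta$ would propagate along $\{s=\text{const}\}$ to $\Gamma$. Hence $Z>0$ for all large $\eta$.

Put $A(\eta)=\int a_\infty Z\,ds$. The equation gives
$$A''=-\int\big[(a_\infty/a)_s+b\,a_\infty/a\big]Z\,ds .$$
Thus $|A''|\le Ce^{-\gamma\eta}A$ for large $\eta$ and some $\gamma>0$. Integrating twice from infinity gives
$$\sup_{t\ge\eta}A(t)\le Ce^{-\gamma\eta}\sup_{t\ge\eta}A(t).$$
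This contradicts $A>0$ for large $\eta$. ∎

For a positive layer, set
$$\mathcal M=\partial_s-u\partial_\eta^2-b,\qquad b=\frac{Q_{\eta\eta}}{2u}.$$
Equation (2) says $(u^2)_s-u(u^2)_{\eta\eta}=\omega^2(q^2)'$. Its linearization in $(u^2,\omega^2)$, with sources $G$ and $k$, is

$$\mathcal MV=\mu(q^2)'+G,\qquad V(\cdot,0)=k,\qquad P:=V-\mu q^2\to0 \text{ uniformly}.\tag{6}$$

**Proposition 6 (nondegeneracy).** For $G=k=0$, the only classical solution of (6) is $V=0$, $\mu=0$. For small $\gamma$, the map $(P,\mu)\mapsto(G,k)$ is an isomorphism
$$C^{2+\alpha}_\gamma\times\mathbb R\to C^\alpha_\gamma\times C^{1+\alpha/2}(\mathbb T).$$
If $G\in\mathcal E$ and $k$ is smooth, then $P\in\mathcal E$.

*Proof.* The equation is $P_s-uP_{\eta\eta}=b(P+\mu q^2)+G$. Since $b\in\mathcal E$, Lemma 4 and Schauder estimates give the last assertion for any classical solution. The map is a compact perturbation of the isomorphism in Lemma 4. It therefore suffices to prove the first assertion.

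Let $V_0=u^2-\frac14\eta Q_\eta$, the generator of Prandtl scaling. From (2),
$$\mathcal M(u^2)=\omega^2(q^2)'-\tfrac12uQ_{\eta\eta},\qquad \mathcal MQ_\eta=0,\qquad \mathcal M(\eta Q_\eta)=-2uQ_{\eta\eta}.$$
Hence $\mathcal MV_0=\omega^2(q^2)'$.

If $G=k=0$, then $Z=\mu\omega^{-2}V_0-V$ belongs to $\mathcal E$, solves $\mathcal MZ=0$, and has trace $\mu\omega^{-2}f^2$. Lemma 5 gives $Z=0$. Thus $\mu=0$ and $V=0$. ∎

### Proof of Theorem 2

(a) Given two layers, put $W_i=\omega_i^{-2}u_i^2(s,\sqrt{\omega_i}\,\eta)$. Both functions solve $W_s-\sqrt W\,W_{\eta\eta}=(q^2)'$, and $W_i-q^2\in\mathcal E$. Their difference satisfies the equation of Lemma 5 with
$$a=\sqrt{W_1},\qquad b=\frac{\partial_\eta^2W_2}{\sqrt{W_1}+\sqrt{W_2}}.$$
Its trace is $(\omega_1^{-2}-\omega_2^{-2})f^2$. So $W_1=W_2$, which gives $\omega_1=\omega_2$ and $u_1=u_2$.

(b) Apply the implicit function theorem to
$$(Q,\mu;f)\mapsto\big(Q_s-\sqrt{Q+\mu q^2}\,Q_{\eta\eta},\ Q(\cdot,0)+\mu q^2-f^2\big).$$
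Its derivative in $(Q,\mu)$ is the isomorphism of Proposition 6. The resulting solutions are smooth by Schauder theory.

(c) Put
$$a_0^2=\min\big(f^2-\Lambda(q^2-q_0^2)\big)>0,\qquad a_1^2=\max f^2+\Lambda\max q^2.$$
For $a\in C^\alpha$ with $a_0\le a\le a_1$, let $(Q,\mu)$ be the solution in Lemma 4 with $G=0$ and $k=f^2$.

Since $Q\to0$, the trace $f^2-\mu q^2$ vanishes somewhere. Thus $0<\mu\le\Lambda$. The maximum principle then gives $a_0^2\le Q+\mu q^2\le a_1^2$.

The Krylov–Safonov estimate provides $\alpha$ and $C_1$, independent of $a$, such that $\|\sqrt{Q+\mu q^2}\|_{C^\alpha}\le C_1$. So $a\mapsto\sqrt{Q+\mu q^2}$ maps
$$\{a:\ a_0\le a\le a_1,\ \|a\|_{C^\alpha}\le C_1\}$$
into itself. This set is convex, and compact for locally uniform convergence. The map is continuous, by Schauder estimates and the uniform decay and uniqueness in Lemma 4.

The Schauder–Tychonoff theorem gives a fixed point $u$, which is smooth by bootstrapping. Take $\omega=\sqrt\mu$. ∎

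## 3. Approximate solutions

Fix a positive layer. Write $\{A,B\}=\nabla^\perp A\cdot\nabla B$. Near the wall,
$$\{A,B\}=J^{-1}(A_yB_s-A_sB_y),\qquad J=1-\kappa(s)y,$$
where $\kappa$ is the curvature. Since $\Omega$ is simply connected, (1) with $\mathbf u=\nabla^\perp\psi$ is equivalent to

$$N(\psi):=\{\psi,\Delta\psi\}-\varepsilon^2\Delta^2\psi=0,\qquad \psi|_{y=0}=0,\quad\psi_y|_{y=0}=f.\tag{7}$$

Choose $y_0$ so small that $(s,y)$ are coordinates for $y\le2y_0$, and $\omega|\partial_y\psi_*-q|\le\frac12\inf u$ there. Let $0\le\chi(y)\le1$ be smooth, equal to $1$ for $y\le y_0/2$, and supported in $y<y_0$.

### The linearized Prandtl operator

Let $\mathcal A$ be the space of profiles
$$\Phi(s,z)=c\,q(s)z+k(s)+B(s,z),\qquad c\in\mathbb R,\quad B\in\mathcal E,\quad \Phi(s,0)=0.$$
The change of variable $\eta=\Psi(s,z)$ preserves $\mathcal E$. We have $\Psi\in\mathcal A$ with $c=\omega$. We also write $u$ for $\Psi_z$.

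Let $\mathcal P(\Psi)=\Psi_z\Psi_{sz}-\Psi_s\Psi_{zz}-\Psi_{zzz}$. For any profile with $u=\Psi_z>0$, the von Mises identity reads
$$2\mathcal P(\Psi)=(u^2)_s-u(u^2)_{\eta\eta},$$
where the right side is computed in the variables $(s,\eta)$. For our layer, $\mathcal P(\Psi)=\omega^2qq'$.

Differentiate this identity along $\Psi+t\Phi$. The variation of $u^2$ at fixed $\eta$ is $2(u\Phi_z-u_z\Phi)$. Moving the evaluation point contributes nothing, because $\mathcal P(\Psi)$ is independent of $\eta$. Hence the linearization $\mathcal P'$ at $\Psi$ satisfies

$$2\mathcal P'\Phi=\mathcal MV,\qquad V=2(u\Phi_z-u_z\Phi)=2u^2(\Phi/u)_z.\tag{8}$$

Consequently, for every $F\in\mathcal E$ there is $\Phi\in\mathcal A$ with
$$\partial_z\mathcal P'\Phi=F,\qquad \Phi_z(s,0)=0.\tag{9}$$
Indeed, solve (6) with $k=0$ and $G=-2\int_z^\infty F$, and put $\Phi=u\int_0^zV/(2u^2)\,dz'$. This lies in $\mathcal A$ because $V/u^2-\mu/\omega^2\in\mathcal E$.

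### The expansion

For $\Phi=cqz+k+B\in\mathcal A$, let $h$ be the harmonic extension of $k$ to $\Omega$. With $z=y/\varepsilon$, define
$$I\Phi=c\psi_*+\varepsilon h+\varepsilon\chi\big(B(s,z)-\varepsilon h_y(s,0)\,ze^{-z}\big).$$
On the wall, $I\Phi=0$ and $\partial_yI\Phi=\Phi_z(s,0)$. For bounded $z$, the function $\varepsilon^{-1}(I\Phi)(s,\varepsilon z)$ is smooth up to $\varepsilon=0$, where it equals $\Phi$.

**Lemma 7.** There are $\Phi_0=\Psi,\Phi_1,\Phi_2,\dots\in\mathcal A$ such that each $\psi^n=\sum_{j=0}^n\varepsilon^jI\Phi_j$ satisfies the boundary conditions in (7), and $\|N(\psi^n)\|_{L^\infty}\le C_n\varepsilon^n$.

*Proof.* For any choice of profiles,
$$\psi^n=\psi^I+\varepsilon\chi\,\mathcal B(s,y/\varepsilon;\varepsilon),\tag{10}$$
where $\Delta\psi^I$ is constant and $\mathcal B$ is a polynomial in $\varepsilon$ with coefficients in $\mathcal E$.

Since $N(\psi^I)=0$, the residual is a finite sum of terms $\varepsilon^iA(s,y)F(s,y/\varepsilon)$. Here $A$ is smooth and supported in $y<y_0$, and $F\in\mathcal E$. Taylor expansion of $A$ in $y=\varepsilon z$ gives, uniformly for $y<y_0$,
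$$\varepsilon N(\psi^n)=\sum_{j\le n}\varepsilon^jF_j(s,z)+O(\varepsilon^{n+1}),\qquad F_j\in\mathcal E.$$

The coefficients can be identified at fixed $(s,z)$. There, $\varepsilon N(\psi)$ is a differential expression in $\varepsilon^{-1}\psi(s,\varepsilon z)$. Its coefficients are smooth in $\varepsilon$, and it reduces to $\partial_z\mathcal P$ at $\varepsilon=0$. So no negative powers occur, $F_0=\partial_z\mathcal P(\Psi)=0$, and
$$F_j=\partial_z\mathcal P'\Phi_j+F_j^0\qquad(j\ge1),$$
where $F_j^0$ depends only on $\Phi_0,\dots,\Phi_{j-1}$. Taking $\Phi_j=0$ shows that $F_j^0\in\mathcal E$. Now use (9) successively to make each $F_j$ vanish. ∎

## 4. Inverting the linearized Navier–Stokes operator

Fix $n$, write $\psi=\psi^n$, and let $\varepsilon$ be small. Constants may depend on $n$ but not on $\varepsilon$. We write $\|\cdot\|$ and $\|\cdot\|_{-1}$ for the norms of $L^2(\Omega)$ and $H^{-1}(\Omega)$. Put
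$$\rho=d+\varepsilon,\qquad X=\nabla^\perp\psi\cdot\nabla,\qquad L\phi=X\Delta\phi+\{\phi,\Delta\psi\}-\varepsilon^2\Delta^2\phi .$$

For $y\le y_0$,
$$\psi_y=\chi u+(1-\chi)\omega q+\omega(\partial_y\psi_*-q)+O(\varepsilon).$$
By the choice of $y_0$ and (10), in this region
$$C^{-1}\le\psi_y\le C,\qquad|\partial_s^i\psi|\le Cy,\qquad|\partial_s^i\partial_y^j\psi|\le C\rho^{1-j}\quad(j\ge1).\tag{11}$$
Away from the wall, $\psi\to\omega\psi_*$ smoothly. In particular $\psi\asymp d$ throughout $\Omega$.

Set $Y=\chi J^{-1}\partial_s$ and $U=\chi\psi_y+1-\chi$. Then $X=UY+W$, where $W=-J^{-1}\psi_s\partial_y$ for $y\le y_0/2$. By (11),
$$U\asymp1,\qquad|YU|\le C,\qquad|\nabla^jU|\le C\rho^{-j},\qquad|W|\le Cd,\qquad|\nabla W|\le C.\tag{12}$$

Hardy's inequality $\|\zeta/d\|\le C\|\nabla\zeta\|$ on $H^1_0$ gives
$$\|F\|_{-1}\le C\|dF\|,\qquad \|\nabla\varphi\|\le C\|d\,\Delta\varphi\|\quad(\varphi\in H^2\cap H^1_0).\tag{13}$$
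It also shows that multiplication by $U^{\pm1}$ is uniformly bounded on $H_0^1$ and on $H^{-1}$.

### 4.1 Gain of derivatives

**Lemma 8.** For $\varphi\in H^4\cap H^2_0$,
$$\|\nabla\varphi\|+\|\nabla Y\varphi\|+\varepsilon\|\varphi\|_{H^2}+\varepsilon^2\|\varphi\|_{H^3}\le C\big(\|\rho\Delta\varphi\|+\|L\varphi\|_{-1}\big).$$

*Proof.* The first and third terms are controlled by (13) and elliptic regularity.

Put $v=Y\varphi$ and $\zeta=v/U$. Both lie in $H_0^2$, since $Y$ is tangent to the wall. By (11),
$$\{\varphi,\Delta\psi\}=-v\Delta U+O(\rho^{-1}|\nabla\varphi|).$$
Since $U\Delta v-v\Delta U=\operatorname{div}(U^2\nabla\zeta)$, we obtain
$$L\varphi=\operatorname{div}(U^2\nabla\zeta)-\varepsilon^2\Delta^2\varphi+E,\tag{14}$$
where
$$E=U[Y,\Delta]\varphi+W\Delta\varphi+O(\rho^{-1}|\nabla\varphi|).$$

The commutator $[Y,\Delta]$ is a fixed smooth second-order operator, so it maps $H^1$ to $H^{-1}$. Integration by parts and (12) give $\|W\Delta\varphi\|_{-1}\le C\|d\,\Delta\varphi\|$. With (13), this yields $\|E\|_{-1}\le C\|\rho\Delta\varphi\|$.

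Next,
$$\Delta\zeta=U^{-1}Y\Delta\varphi+U^{-1}[\Delta,Y]\varphi+2\nabla U^{-1}\cdot\nabla v+v\,\Delta U^{-1}.$$
Multiply by $\Delta\varphi$ and integrate. Integrate the first term by parts, using that $\operatorname{div}(U^{-1}Y)$ is bounded. For the last two terms, use $|\nabla U^{-1}|\le C/\varepsilon$ and $|\Delta U^{-1}|\le C/(\varepsilon d)$. This gives
$$\varepsilon^2\Big|\int\Delta\varphi\,\Delta\zeta\Big|\le C\varepsilon^2\|\Delta\varphi\|^2+C\varepsilon\|\Delta\varphi\|\,\|\nabla v\|.$$

Testing (14) with $\zeta$ now bounds $\|\nabla\zeta\|\asymp\|\nabla v\|$ as claimed. Equation (14) then bounds $\varepsilon^2\|\Delta^2\varphi\|_{-1}$, and hence $\varepsilon^2\|\varphi\|_{H^3}$. ∎

### 4.2 Confinement of vorticity

Let $K=\{d>y_0\}$. The next lemma uses only that the streamlines near the wall are closed. This is why the interior eddy structure plays no role.

**Lemma 9.** If $w\in H^2(\Omega)$, $\int_Kw=0$ and $Xw-\varepsilon^2\Delta w=H$, then
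$$\|d^2w\|\le C\big(\varepsilon^3\|\nabla w\|+\varepsilon^{-2}\|\rho^4H\|\big).$$

*Proof.* Fix $t_0>0$, independent of $\varepsilon$, with $\{\psi\le t_0\}\subset\{y<y_0/2\}$. Put $r=\min(\psi,t_0)$. Then $r\asymp d$, $|\nabla r|\le C$ and $Xr=0$.

The one-dimensional Hardy inequality near the wall and Poincaré's inequality on $\{d>y_0/2\}$ give
$$\|r^2w\|\le C\|r^3\nabla w\|.\tag{15}$$

*First test.* Multiplying the equation by $r^6w$ gives
$$\varepsilon^2\|r^3\nabla w\|^2=\int r^6wH-6\varepsilon^2\int_{\psi<t_0}r^5w\,\nabla\psi\cdot\nabla w.\tag{16}$$

On $\{\psi<t_0\}$ use the coordinates $(s,t)=(s,\psi)$. The area element is comparable to $ds\,dt$, and $X=J^{-1}\psi_y\,\partial_s|_t$. Let $\bar w(t)$ be the $s$-average of $w$. Poincaré's inequality on each streamline gives
$$\|r^2(w-\bar w)\|_{L^2(\psi<t_0)}\le C\|r^2Xw\|.$$
So $w-\bar w$ contributes at most $C\varepsilon^2\|r^2Xw\|\,\|r^3\nabla w\|$ to the last term of (16).

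For the mean, integrate the equation over $\{\psi>t\}$. The transport term drops out, leaving
$$\varepsilon^2\oint_{\psi=t}\frac{\nabla\psi}{|\nabla\psi|}\cdot\nabla w=\int_{\psi>t}H=:S(t).$$
By the coarea formula, $\bar w$ contributes $-6\int_0^{t_0}t^5\bar wS\,dt$ to (16). Since $|S'(t)|\le C\int|H(s,t)|\,ds$, Hardy's inequality gives
$$\int_0^{t_0}t^6S^2\,dt\le CS(t_0)^2+C\int_0^{t_0}t^8|S'|^2\,dt\le C\|r^4H\|^2.$$
Thus this contribution, like $\int r^6wH$, is at most $C\|r^2w\|\,\|r^4H\|$. Using (15), we conclude that
$$\|r^3\nabla w\|\le C\|r^2Xw\|+C\varepsilon^{-2}\|r^4H\|.\tag{17}$$

*Second test.* Multiply the equation by $r^4Xw$. Since $\int r^4X|\nabla w|^2=0$,
$$\|r^2Xw\|^2=\int r^4H\,Xw-\varepsilon^2\int(\nabla r^4\cdot\nabla w)\,Xw-\varepsilon^2\int r^4\,\partial_iX_j\,\partial_iw\,\partial_jw .$$
By (12), $|Yw|\le C|Xw|+Cd|\nabla w|$. Therefore
$$|\partial_iX_j\,\partial_iw\,\partial_jw|\le C|\nabla w|^2+Cd^{-1}|\nabla w|\,|Xw|.$$
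It follows that
$$\|r^2Xw\|\le C\big(\|r^2H\|+\varepsilon^2\|r\nabla w\|+\varepsilon\|r^2\nabla w\|\big).$$

Insert this in (17). Use $r^2\le C\varepsilon^{-2}\rho^4$ and $\varepsilon^2r+\varepsilon r^2\le\delta r^3+C_\delta\varepsilon^3$. For small $\delta$, the term $\delta\|r^3\nabla w\|$ is absorbed, and (15) finishes the proof. ∎

### 4.3 The inverse

**Proposition 10.** For small $\varepsilon$, the operator $L:H^4\cap H^2_0\to L^2$ is invertible, and $\|\phi\|_{H^4}\le C\varepsilon^{-9}\|L\phi\|$.

*Proof.* **Step 1: splitting off the core vorticity.** Let $\Phi_*=qz(1-e^{-z})$ and
$$\phi_*=I\Phi_*=\psi_*-\chi\,q\,y\,e^{-y/\varepsilon}\in H^2_0.$$
Given $\phi$, write $\phi=c\phi_*+\varphi$, where $c$ is the mean of $-\Delta\phi$ over $K$. Then $w=\Delta\varphi$ has mean zero on $K$.

Each of $\Delta\psi$ and $\Delta\phi_*$ is a constant plus a function $g$ supported in $y<y_0$, with
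$$|\partial_s^i\partial_y^jg|\le C_m\,\varepsilon^{-1-j}(\varepsilon/\rho)^m\quad\text{for every }m.$$
Also $|\psi_s|+|\partial_s\phi_*|\le Cy$. Hence $|L\phi_*|\le C_m\varepsilon^{-1}(\varepsilon/\rho)^m$, which gives
$$\|L\phi_*\|_{-1}\le C\varepsilon^{1/2},\qquad\|\rho^4L\phi_*\|\le C\varepsilon^{7/2}.\tag{18}$$
The same bounds on $g$ give
$$\rho^4|\{\varphi,\Delta\psi\}|\le C\varepsilon^3\big(|\nabla\varphi|+|Y\varphi|/d\big).\tag{19}$$

We claim that
$$|c|+\varepsilon^{-1/2}\|\rho w\|\le C\varepsilon^{-7/2}\|L\phi\|.\tag{20}$$
Suppose not. Then along a sequence $\varepsilon\to0$ there are functions $\phi$ with
$$|c|+\varepsilon^{-1/2}\|\rho w\|=1,\qquad\|L\phi\|=o(\varepsilon^{7/2}).\tag{21}$$

**Step 2: bounds and tightness.** Lemma 8 and (18) give
$$\|\nabla\varphi\|+\|\nabla Y\varphi\|+\varepsilon\|\varphi\|_{H^2}+\varepsilon^2\|\varphi\|_{H^3}\le C\varepsilon^{1/2}.\tag{22}$$
The function $w$ solves $Xw-\varepsilon^2\Delta w=H$, where
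$$H=L\phi-cL\phi_*-\{\varphi,\Delta\psi\}.$$
By (18), (19), (22) and Hardy's inequality, $\|\rho^4H\|\le C\varepsilon^{7/2}$. Lemma 9 yields $\|d^2w\|\le C\varepsilon^{3/2}$. So for every $R\ge1$,
$$\|\rho w\|_{L^2(d>R\varepsilon)}\le C\varepsilon^{1/2}/R.\tag{23}$$

**Step 3: the limit vanishes.** Put $\Theta^\varepsilon(s,z)=\varepsilon^{-1}\varphi(s,\varepsilon z)$ for $z<y_0/(2\varepsilon)$. By (21) and (22), the functions
$$\Theta^\varepsilon_z,\quad\Theta^\varepsilon_{sz},\quad\Theta^\varepsilon_{zz},\quad\Theta^\varepsilon_{zzz},\quad(1+z)\,\varepsilon w(s,\varepsilon z)$$
are bounded in $L^2(ds\,dz)$. Also $\Theta^\varepsilon=\Theta_z^\varepsilon=0$ at $z=0$.

Along a subsequence, $c\to c_0$ and $\Theta^\varepsilon\to\Theta$, weakly in $H^1$ and strongly in $L^2$ on bounded sets. Moreover, $\varepsilon w(s,\varepsilon z)\to\Theta_{zz}$ in distributions. Thus
$$\Theta_z,\ \Theta_{sz},\ (1+z)\Theta_{zz},\ \Theta_{zzz}\in L^2(\Sigma),\qquad\Theta=\Theta_z=0\ \text{ at }z=0.\tag{24}$$

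In the variables $(s,z)$, the expression $\varepsilon L\phi$ is a linear operator applied to $c\Phi_*+\Theta^\varepsilon$. Its coefficients converge locally smoothly to those of $\partial_z\mathcal P'$. So $\Phi=c_0\Phi_*+\Theta$ satisfies $\partial_z\mathcal P'\Phi=0$ in distributions.

We now identify the constant of integration. We have
$$\mathcal P'\Theta=u\Theta_{sz}+\Psi_{sz}\Theta_z-\Psi_s\Theta_{zz}-u_z\Theta_s-\Theta_{zzz}.$$
This lies in $L^2(\Sigma)$, by (24), the bound $|\Psi_s|\le Cz$, and Hardy's inequality for $\Theta_s/z$. Also $\mathcal P'\Phi_*-2\omega qq'\in\mathcal E$. Hence $\mathcal P'\Phi-2c_0\omega qq'$ is square integrable and independent of $z$, so it is zero.

By (8), the function $V=2u^2(\Phi/u)_z$ satisfies
$$\mathcal MV=\mu(q^2)',\qquad V(\cdot,0)=0,\qquad \mu=2c_0\omega.$$
By (24), $P=V-\mu q^2$ has $P,P_\eta,P_{\eta\eta}\in L^2(\Sigma)$. The equation then gives $P_s\in L^2(\Sigma)$. The parabolic Sobolev embedding in one space dimension shows that $P$ is Hölder continuous and tends uniformly to zero. It is classical by parabolic regularity.

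Proposition 6 gives $\mu=0$ and $V=0$. Since $\Phi(s,0)=0$, we conclude that $c_0=0$ and $\Theta=0$.

**Step 4: contradiction.** Split $\|\nabla\varphi\|^2=-\int\varphi w$ at $d=R\varepsilon$. By (21)–(23) and Hardy's inequality,
$$\varepsilon^{-1}\|\nabla\varphi\|^2\le C\|\Theta^\varepsilon\|_{L^2(z<R)}+C/R .$$
Letting $\varepsilon\to0$ and then $R\to\infty$ shows that $\|\nabla\varphi\|=o(\varepsilon^{1/2})$. By (22),
$$\varepsilon^2\|w\|^2=-\varepsilon^2\int\nabla\varphi\cdot\nabla w=o(\varepsilon).$$
By (23), $\|\rho w\|\le(1+R)\varepsilon\|w\|+C\varepsilon^{1/2}/R$. Hence $\|\rho w\|=o(\varepsilon^{1/2})$. Together with $c\to0$, this contradicts (21). So (20) holds.

**Step 5: conclusion.** Combine (20), (18), Lemma 8 and $\|\phi_*\|_{H^3}\le C\varepsilon^{-3/2}$. This gives $\|\phi\|_{H^3}\le C\varepsilon^{-5}\|L\phi\|$. The definition of $L$ and (11) give
$$\varepsilon^2\|\phi\|_{H^4}\le C\big(\|L\phi\|+\varepsilon^{-2}\|\phi\|_{H^3}\big),$$
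which proves the stated bound. Finally, $L$ is a compact perturbation of $-\varepsilon^2\Delta^2$. Being injective, it is invertible. ∎

## 5. Proofs of Theorem 1 and Corollary 3

*Proof of Theorem 1.* Fix $n\ge20$. For $\phi\in H^4\cap H_0^2$, the function $\psi^n+\phi$ solves (7) exactly when
$$\phi=-L^{-1}\big(N(\psi^n)+\{\phi,\Delta\phi\}\big).$$
We have $\|\{\phi_1,\Delta\phi_2\}\|\le C\|\phi_1\|_{H^4}\|\phi_2\|_{H^4}$. Consider the ball $\|\phi\|_{H^4}\le\varepsilon^{n-10}$. By Lemma 7 and Proposition 10, the right side has norm at most $C\varepsilon^{n-9}$ on this ball, and Lipschitz constant at most $C\varepsilon^{n-19}$.

So for $\varepsilon\le\varepsilon_n$ there is a fixed point in the ball. It is smooth by elliptic regularity.

To obtain one family valid to all orders, shrink the $\varepsilon_n$ so that they decrease to $0$ and
$$\|I\Phi_j\|_{H^4}\le\varepsilon^{-3}\qquad(j\le n,\ \varepsilon\le\varepsilon_n).$$
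This is possible because $\|I\Phi_j\|_{H^4}\le C_j\varepsilon^{-5/2}$. For $\varepsilon_{n+1}<\varepsilon\le\varepsilon_n$, let $\psi_\varepsilon$ be the solution built from $\psi^n$. Then for every fixed $m$,
$$\|\psi_\varepsilon-\psi^m\|_{H^4}=O(\varepsilon^{m-2}).$$

Put $\mathbf u^\nu=\nabla^\perp\psi_\varepsilon$. By construction,
$$\nabla^\perp\psi^m=\omega\mathbf u_*+\chi\,(\Psi_z-\omega q)\,\tau+O(\varepsilon)$$
uniformly in $\Omega$. By (10), on compact subsets $-\Delta\psi^m$ equals a constant $\omega+O(\varepsilon)$, up to an exponentially small error. Since $H^4\subset C^2(\overline\Omega)$ and $m$ is arbitrary, all the assertions follow. ∎

*Proof of Corollary 3.* By Theorems 1 and 2(c), it suffices to check (4) and identify $\omega$.

(i) For $f=q$ we have $\Lambda=1$, and (4) reads $q_0^2>0$. So (4) holds for $f=q+\delta g$ with $\delta$ small. The solution in [5, Theorem 3] has small, decaying $Q$, and is smooth by parabolic regularity. It is therefore a positive layer, and by Theorem 2(a) it coincides with ours.

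(ii) Here $q\equiv R/2$, so (4) holds for every $f>0$. Equation (2) becomes $2u_s=Q_{\eta\eta}$. Thus $\int Q\,ds$ is affine in $\eta$. It tends to zero, so it vanishes identically. Evaluating at $\eta=0$ gives the formula.

(iii) For constant $f$, condition (4) says $\max q<\sqrt2\,\min q$. On an ellipse with semiaxes $a\ge b$, the function $\psi_*$ is a multiple of $1-x_1^2/a^2-x_2^2/b^2$. Hence $\max q/\min q=a/b$. ∎
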